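\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\bT}{\mathbb T}
\newcommand{\bC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\re}{\operatorname{Re}}

\title{\bf On the vanishing surface tension limit\\ of unstable Hele-Shaw flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We prove that a smooth Hele-Shaw flow without surface tension need not be the limit of the flows with small surface tension and the same initial interface. Convergence in $C^\infty$ fails on every time interval extending beyond the arrival of the daughter singularity predicted by Tanveer. This applies to all Saffman fingers narrower than half the channel and to all noncircular elliptic bubbles. For ellipses even the curvature fails to converge, and for nearly circular ones we determine the time of failure up to a constant factor.
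\\[1mm]
{\it MSC 2020:} 76D27, 35R35, 35B25.

\tableofcontents

\section{Introduction and main results}

The displacement of a viscous fluid by air in a Hele-Shaw cell has been a basic model of pattern formation since Saffman and Taylor \cite{ST}. Without surface tension the problem is ill-posed, but it has many explicit analytic solutions, some of which exist for all time \cite{Sa,Ho1,Ho2}. With a surface tension $\e>0$ it is a parabolic equation of third order. Its Cauchy theory goes back to Duchon-Robert \cite{DR}, Constantin-Pugh \cite{CP} and Escher-Simonett \cite{ES}; see \cite{CHN} for recent developments. One would like to know whether a smooth solution with $\e=0$ is the limit, as $\e\to0$, of the solutions with the same initial interface.

In the stable regime the limit is regular, as proved by Ambrose \cite{Am} and Flynn-Nguyen \cite{FN}. In the unstable regime Tanveer \cite{Ta} predicted, by matched asymptotics, that it is not. Surface tension should create a ``daughter singularity'' in the analytic continuation of the interface. This singularity reaches the interface at a time $T_d$ independent of $\e$, possibly while the solution with $\e=0$ is still smooth, and then the two flows should separate. The scenario was developed by Siegel-Tanveer \cite{SiT} and Siegel-Tanveer-Dai \cite{STD}, and it is supported by the computations of Dai-Shelley \cite{DS} and Ceniceros-Hou \cite{CH}. The closest rigorous results concern steady fingers (Tanveer-Xie \cite{TX,XT}) and a formal inner equation for small times (Costin-Tanveer \cite{CT}). To our knowledge, the failure of the limit has not been proved for any smooth solution of the evolution problem.

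\smallskip
The aim of this paper is to prove this failure. Theorem \ref{thm:1} shows that convergence in $C^\infty$ is impossible on $[0,T]$ for every $T>T_d$. No smallness is assumed and no noise is added to the data. Theorem \ref{thm:2} shows, for elliptic bubbles, that the curvature itself does not converge. For nearly circular ellipses it also shows that the limit does hold up to a time comparable to $T_d$.

\smallskip
One of our tools is a result of Berti-Maspero-Ventura \cite{BMV}: once the domain is flattened, a nonlocal boundary operator becomes an analytic map on an algebra of analytic functions in which the boundary and the datum have the same regularity. In Section \ref{sec:2} we prove a similar analyticity property for the Cauchy transform of a curve far from flat, in order to build approximate solutions of any order. In Section \ref{sec:3} we use their theorem on the Dirichlet-Neumann operator directly. We combine it with two classical tools: Richardson's moments \cite{Ri,Ho2}, and stability estimates for ill-posed problems under an a priori bound, due to Carleman \cite{Ca} and John \cite{Jo}.

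\smallskip
\noindent{\bf Notation.} We identify $\theta\in\bT:=\mathbb R/2\pi\mathbb Z$ with $\zeta=e^{i\theta}$, and $D:=-i\pa_\theta$. A prime is a complex derivative, and $\Pi_+$ is the projector on the strictly positive Fourier modes. For $\sigma\ge0$, the space $H^{\sigma,r}$ has the norm
$$
\|u\|_{\sigma,r}^2:=\sum_{k\in\mathbb Z}e^{2\sigma|k|}\langle k\rangle^{2r}|u_k|^2,\qquad \langle k\rangle:=\max(1,|k|).
$$
The constants $C$ never depend on $\e$.

\subsection{Daughter singularities}

{\bf The Hele-Shaw equations.} We treat together the \emph{radial} geometry $\bC$ and the \emph{channel} geometry $\bC/2\pi i\mathbb Z$. A smooth simple closed curve $\Gamma(t)$ separates the air $B(t)$, on its left, from the fluid. In the radial case $B(t)$ is bounded. In the channel $\Gamma(t)$ winds around the cylinder and $B(t)$ contains the end $\re z\to-\infty$. Let $\tau\in\bC$ be the unit tangent, $\kappa$ the curvature ($d\tau=i\kappa\tau\,ds$), and $V$ the velocity along the normal $n$ pointing into the fluid. The pressure solves
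\begin{equation}\label{HS}
\Delta p=0\ \text{ in the fluid},\qquad p=-\e\kappa,\quad V=-\pa_np\ \text{ on }\Gamma(t),
\end{equation}
and $p+\log|z|$, respectively $p+\re z$, is bounded. The fluid is the image of $|\zeta|>1$ under a unique conformal map of the form
\begin{equation}\label{maps}
f=a\zeta+\sum_{n\ge0}c_n\zeta^{-n},\ a>0,\qquad\text{respectively}\qquad f=\log\zeta+\sum_{n\ge0}c_n\zeta^{-n},\ c_0\in\mathbb R .
\end{equation}
In both cases \eqref{HS} amounts to
\begin{equation}\label{PG}
\cR_\e[f]:=\re\big(f_t\,\overline{\zeta f'}\big)-1+\e|D|\kappa=0\qquad\text{on }|\zeta|=1 .
\end{equation}

\noindent{\bf The daughter time.} From now on $f$ is a solution with $\e=0$ which is real analytic on $\bT\times[0,T]$, and $\Gamma(t),B(t)$ refer to it. Since $V=1/|f'|>0$, the sets $B(t)$ increase strictly. The Schwarz function $S(\cdot,t)$ is the holomorphic function equal to $\bar z$ on $\Gamma(t)$. Its derivative extends holomorphically to $B(T)\setminus B(t)$, see Section \ref{sec:2}. We set
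$$
T_d:=\sup\big\{T'\le T\ :\ S'(z,t)\ne0\ \text{ for all } t\in[0,T'],\ z\in\overline{B(T')}\setminus B(t)\big\}>0 .
$$
We say that \emph{a daughter singularity arrives at $T_d$} if $T_d<T$ and there is $z_0\in\Gamma(T_d)$ with
\begin{equation}\label{H}
S'(z_0,0)=0,\quad S''(z_0,0)\neq0,\quad \pa_tS'(z_0,0)\ne0,\quad S'(z_0,t)\ne0\ \text{ for }0<t\le T_d .
\end{equation}
Thus $S'$ has initially a simple zero $z_0$ in the fluid, the zero moves away, and at time $T_d$ the interface reaches the place where it started.

\begin{teo}\label{thm:1}
{\bf (Failure of the limit)} Assume that a daughter singularity arrives at $T_d<T$. Then there exist $m\in\mathbb N$ and $c,\e_0>0$ such that, for every $0<\e<\e_0$, any smooth solution $f^\e$ of \eqref{PG} on $[0,T]$ with $f^\e(\cdot,0)=f(\cdot,0)$ satisfies
$$
\sup_{0\le t\le T}\|f^\e(\cdot,t)-f(\cdot,t)\|_{C^m(\bT)}\ge c .
$$
\end{teo}

The theorem covers the two classical families of explicit solutions. Saffman's fingers \cite{Sa}, of relative width $\lambda\in(0,1)$, exist for all time and are given by
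\begin{equation}\label{finger}
f=\log(q\zeta)+2(1-\lambda)\log\frac{1+q/\zeta}{1-q^2},\qquad q\,(1-q^2)^{-2\lambda(1-\lambda)}={\rm const}\cdot e^t,\quad 0<q<1 .
\end{equation}
The bubbles with $n$-fold symmetry, $n\ge2$, are
\begin{equation}\label{nfold}
f=a\Big(\zeta+\frac{q}{n-1}\zeta^{1-n}\Big),\qquad q={\rm const}\cdot a^{n-2},\qquad a^2\Big(1-\frac{q^2}{n-1}\Big)=2t+{\rm const},
\end{equation}
as long as $0<q<1$. For $n=2$ they are ellipses and exist for all time.

\begin{cor}\label{cor}
{\bf (Fingers and bubbles)} For every finger \eqref{finger} with $\lambda<\frac12$, and for every bubble \eqref{nfold}, a daughter singularity arrives strictly within the lifespan. Hence Theorem \ref{thm:1} applies for all $T>T_d$ in the lifespan. The time $T_d$ is the one at which the tip $f(1,t)$ reaches the point $z_0$ obtained by setting $t=0$ in \eqref{z0f}, respectively \eqref{z0b}.
\end{cor}

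Theorem \ref{thm:1} is proved in Section \ref{sec:2} and Corollary \ref{cor} in Appendix \ref{app:B}. We add some comments.
\\[1mm]
1. In \cite{Ta} the daughter is born at a zero of $f'(\cdot,0)$ in the unit disc, and it travels like the singularities of $f$. Along this motion the reflected point $f(1/\bar\zeta,t)$ is at rest. This point is our $z_0$, so $T_d$ is the time predicted in \cite{Ta,SiT,STD}.
\\[1mm]
2. {\it Selection.} The fingers with $\lambda<\frac12$ are excluded by the initial value problem itself. This is a dynamical counterpart of the nonexistence of narrow steady fingers in \cite{TX}.
\\[1mm]
3. {\it What is not proved.} Before $T_d$ there are approximate solutions of every order (Proposition \ref{prop:app}), but we do not prove that the true solutions converge up to $T_d$. The integer $m$ depends on $T$. We do not claim that convergence fails in $C^0$ or $C^1$.

\subsection{Elliptic bubbles}

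For ellipses we can lower the regularity to that of the curvature, and we can also bound the time of failure from below. Fix $b\in(0,1)$. The solution \eqref{nfold} with $n=2$, $q=b$ and initial area $\pi$ is
\begin{equation}\label{ell}
\Gamma(t)=\big\{a(t)e^{\eta_*(x)+ix}\big\},\qquad a(t):=\sqrt{1+2t},\qquad \eta_*=\tfrac12\log(1-b^2)+\sum_{j\ge1}\frac{b^j}{j}\cos 2jx ,
\end{equation}
where $a$ now denotes the dilation factor and $x\in\bT$ the polar angle. By \eqref{z0b}, the daughter arrives when
$$
a(t)=a_d:=\frac{1+b^2}{\sqrt b\,(1+b)} .
$$
A solution of \eqref{HS} is a \emph{polar graph} if it has the form $\Gamma^\e(t)=\{a(t)e^{\eta^\e(x,t)+ix}\}$.

\begin{teo}\label{thm:2}
{\bf (Elliptic bubbles)} There are absolute constants $b_0,C_*>0$ such that the following holds for the solutions of \eqref{HS} with $\Gamma^\e(0)=\Gamma(0)$.
\begin{enumerate}
\item If $b\le b_0$ and $a(T)\le a_d/C_*$, then for small $\e$ the solution exists on $[0,T]$, it is a polar graph, and $\sup_{t\le T}\|\eta^\e-\eta_*\|_{C^m}\le C_{b,m}\,\e$ for every $m$.
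\item For every $b\in(0,1)$ there are $T,c,\e_0>0$ such that, for $0<\e<\e_0$, no smooth solution on $[0,T]$ is a polar graph with $\sup_{t\le T}\|\eta^\e-\eta_*\|_{H^2}\le c$. If $b\le b_0$ one can take $a(T)=C_*a_d$.
\end{enumerate}
\end{teo}

Theorem \ref{thm:2} is proved in Section \ref{sec:3}. By Howison \cite{Ho1}, the only smooth bubbles with $\e=0$ that grow forever and fill the plane are the ellipses. Discs solve \eqref{HS} for every $\e$. So, among these bubbles, \emph{only the discs are limits in $H^2$, on every bounded time interval, of the flows with surface tension and the same initial interface}.

\section{Failure of the limit after the daughter time}\label{sec:2}

In this section we prove Theorem \ref{thm:1}. We first rewrite the equation in terms of a holomorphic function.
\\[1mm]
{\bf The Cauchy transform.} Set $K(z):=1/z$, $\iota:=0$ in the radial case, and $K(z):=1/(e^z-1)$, $\iota:=1$ in the channel. In the channel, holomorphic functions on the air side are always required to vanish as $\re z\to-\infty$. Let $g$ be a conformal map of the form \eqref{maps}, with smooth curve $\Gamma_g$ and air region $B_g$. Define
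$$
\cC_g\phi(\xi):=\frac1{2\pi i}\oint_{\Gamma_g}\phi(z)K(z-\xi)\,dz,\qquad \xi\notin\Gamma_g .
$$
Let $F_g:=\cC_g[\bar z+\iota z]$ in $B_g$, and $S^e_g:=-\cC_g[\bar z+\iota z]$ in the fluid. By the Plemelj formula, $\bar z+\iota z=F_g+S^e_g$ on $\Gamma_g$. Therefore, wherever $F_g$ continues holomorphically into the fluid,\begin{equation}\label{Sprime}
S_g'=F_g'+(S_g^e)'-\iota,\qquad\text{and}\qquad \tau=(S_g')^{-1/2}\ \text{ on }\Gamma_g .
\end{equation}
The next lemma is classical \cite{Ri,Ho2}; a proof is in Appendix \ref{app:A}.

\begin{lem}\label{lem:C}
{\bf (Moments)} (i) Let $\phi$ be smooth on $\Gamma_g$ and $E$ holomorphic near $\overline{B_g}$. Then $\cC_g\phi=E$ in $B_g$ if and only if $\Pi_+[\zeta g'\,(\phi-E)\circ g]=0$.

(ii) Let $g$ depend on $t$. If $h$ is holomorphic near the closure of the fluid and vanishes at infinity, then
\begin{equation}\label{mom}
\oint_{\Gamma_g}hV\,ds=\e\oint_{\Gamma_g}h''\tau\,dz+\int_\bT (h\circ g)\,\cR_\e[g]\,d\theta .
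\end{equation}
In particular
\begin{equation}\label{Ft}
\pa_tF_g=2i\e\,(\cC_g\tau)''+\cC_g\Big[\frac{2\cR_\e[g]}{\zeta g'}\Big]\qquad\text{in }B_g .
\end{equation}
\end{lem}

By \eqref{Ft} with $\e=0$, all the functions $F_{f(t)}$ are restrictions of one function $F$, holomorphic in $B(T)$. By \eqref{Sprime}, $S'(\cdot,t)$ is then holomorphic on $B(T)\setminus B(t)$, and it is analytic in $t$.

For $t<T_d$, the function $\tau=S'^{-1/2}$ continues to $B(T_d)\setminus B(t)$. Moving the contour outwards, we continue $\cC_{f(t)}\tau$ from $B(t)$ to $B(T_d)$. Outside $\overline{B(t)}$ the continuation equals
\begin{equation}\label{cont}
S'(\xi,t)^{-1/2}+\frac1{2\pi i}\oint_{\Gamma(t)}\tau K(z-\xi)\,dz .
\end{equation}
With this understanding we define the first correction
\begin{equation}\label{F1}
F_1(\cdot,t):=2i\int_0^t(\cC_{f(t')}\tau)''\,dt',\qquad 0\le t\le T ,
\end{equation}
which is holomorphic in $B(T_d)$. The proof of Theorem \ref{thm:1} rests on the following three results.

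\begin{prop}\label{prop:app}
{\bf (Approximate solutions)} Let $T_2<T_d$ and $N\in\mathbb N$. For small $\e$ there are maps $g(t)$, $t\in[0,T_2]$, of the form \eqref{maps} and $C^1$ in time, such that, uniformly in $t$,
\begin{equation}\label{app}
g(0)=f(0),\qquad \|g-f\|_{C^k(\bT)}\le C_k\e\ \ \forall k,\qquad \|\cR_\e[g]\|_{L^2(\bT)}\le C\e^N .
\end{equation}
Moreover $F_{g(t)}=F+\e F_1(\cdot,t)+O(\e^2)$ uniformly on $B(T_2)$.
\end{prop}

\begin{prop}\label{prop:st}
{\bf (Conditional stability)} Let $0<T_1<T_2\le T$. There is $\beta\in(0,1)$, depending only on $f,T_1,T_2$, with the following property. Let $f^\e$ solve \eqref{PG} with $f^\e(0)=f(0)$, and assume that $f^\e-f\to0$ in $C([0,T_2];C^k(\bT))$ for all $k$ along a sequence $\e\to0$. If $g$ satisfies \eqref{app} for some $N$, then along this sequence
$$
\sup_{t\le T_1}\|f^\e-g\|_{C^1(\bT)}\le C\e^{\beta N}.
$$
\end{prop}

\begin{lem}\label{lem:br}
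{\bf (Branch point)} Assume \eqref{H} and let $T_d<T_*<T$. There are functions $P,Q$, holomorphic near $z_0$, with $Q(z_0)\neq0$, such that
$$
F_1(\xi,T_*)=P(\xi)+(\xi-z_0)^{-3/2}Q(\xi)\qquad\text{for }\xi\in B(T_d)\text{ near }z_0 .
$$
\end{lem}

We first deduce the theorem and prove these three statements afterwards.

\smallskip
\noindent{\bf Proof of Theorem \ref{thm:1}.} If the theorem is false, there are $\e_j\to0$ and solutions with $\sup_t\|f^{\e_j}-f\|_{C^j}\to0$. We work along this sequence. Fix $T_*\in(T_d,T)$. Proposition \ref{prop:st} with $g=f$ and $N=1$ gives an exponent $\beta_*\in(0,1)$ such that
\begin{equation}\label{rough}
\sup_{t\le T_*}\|f^\e-f\|_{C^1}\le C\e^{\beta_*}.
\end{equation}
Put $H^\e:=(F_{f^\e(T_*)}-F)/\e$. We claim that, on every compact set $Y\subset B(T_d)$,
\begin{equation}\label{claim}
H^\e=F_1(\cdot,T_*)+O(\e^{\beta_*}),
\end{equation}
\emph{with the same exponent for all $Y$}. Choose $T_1<T_2<T_d$ with $Y\subset B(T_1)$. Propositions \ref{prop:app} and \ref{prop:st}, with $N$ large, give $\|f^\e(T_1)-g(T_1)\|_{C^1}\le C\e^2$. Hence
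$$
F_{f^\e(T_1)}=F+\e F_1(\cdot,T_1)+O(\e^2)\qquad\text{on }Y .
$$
For $T_1\le t\le T_*$ the set $Y$ lies in the air, at a fixed distance from the curves. So \eqref{Ft} and \eqref{rough} give $\pa_tF_{f^\e}=2i\e(\cC_{f}\tau)''+O(\e^{1+\beta_*})$ on $Y$. Integrating in time we get \eqref{claim}.

Let $\Delta(\rho)\subset B(T_d)$ be a small disc of radius $\rho$, tangent to $\Gamma(T_d)$ at $z_0$, and let $\Delta(\rho')$ denote the concentric discs. For $\rho$ small, $\overline{\Delta(2\rho)}\subset B(T_*)$ and the function
$$
W^\e:=(\xi-z_0)^3(H^\e-P)^2-Q^2
$$
is holomorphic on $\Delta(2\rho)$, with $|W^\e|\le C\e^{-2}$. For each $\rho'<\rho$, Lemma \ref{lem:br} and \eqref{claim} give $|W^\e|\le C_{\rho'}\e^{\beta_*}$ on $\Delta(\rho')$. By Hadamard's three circles theorem,
$$
|Q(z_0)|^2=|W^\e(z_0)|\le C_{\rho'}\,\e^{\beta_*\omega-2(1-\omega)},\qquad \omega:=\frac{\log2}{\log(2\rho/\rho')} .
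$$
The exponent is positive for $\rho'$ close to $\rho$. Letting $\e\to0$ we obtain $Q(z_0)=0$, a contradiction. \qed

\smallskip
\noindent{\bf Proof of Lemma \ref{lem:br}.} We split the integral \eqref{F1} at a small time $t_1>0$.

Each time in $[t_1,T_*]$ has a neighborhood on which $\cC_{f(t)}\tau$ extends holomorphically and boundedly to a fixed disc around $z_0$. For a time before $T_d$ this follows from \eqref{cont} and the last condition in \eqref{H}. At $T_d$ we push the contour slightly across the analytic curve $\Gamma(T_d)$. After $T_d$ we have $z_0\in B(t)$. By compactness, $[t_1,T_*]$ contributes a function holomorphic near $z_0$. So does the second term of \eqref{cont} on $[0,t_1]$.

It remains to consider $\int_0^{t_1}S'(\xi,t)^{-1/2}dt$. By \eqref{H}, near $(z_0,0)$ we may use $u=S'(\xi,t)$ as a coordinate in place of $t$. Then $dt=\sum_k j_k(\xi)u^k\,du$ with $j_0(z_0)\ne0$, and a primitive of the integrand is $u^{1/2}\sum_kj_k(\xi)u^k/(k+\frac12)$. Its value at $t=t_1$ is holomorphic near $z_0$. Its value at $t=0$ is $(\xi-z_0)^{1/2}$ times a holomorphic function which does not vanish at $z_0$. Differentiating twice we obtain the lemma. \qed

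\paragraph{Proof of Proposition \ref{prop:app}: the iteration.} For a function $u$ on $\bT$ let $\cP u:=u_0+2\sum_{k<0}u_k\zeta^k$. If $u$ is real, $\cP u$ is the function holomorphic in $|\zeta|>1$, and real at infinity, with real part $u$. Fix times $T_2<t_*<t_{N+1}<\dots<t_1<t_0<T_d$. We write $H^\infty(B)$ for the space of bounded holomorphic functions on $B$.

\smallskip
{\it Step 1: the curve depends analytically on its Cauchy transform.} Take $\sigma>0$ so small that, for $t\le T_2$, the map $f(t)$ is conformal near $|\zeta|\ge e^{-\sigma}$ and sends $e^{-\sigma}\le|\zeta|\le e^\sigma$ into a fixed compact subset of $B(t_*)$. Consider maps $g$ of the form \eqref{maps} with $g-f(t)$ small in the algebra $H^{\sigma,1}$, and $E\in H^\infty(B(t_*))$. Define
$$
\Psi(t,g,E):=\Big(\Pi_+\big[\zeta f'\,(\bar g+\iota g-(F+E)\circ g)\big],\ \ \oint_{\Gamma_g}\re z\,d\operatorname{Im}z-\oint_{\Gamma(t)}\re z\,d\operatorname{Im}z\Big).
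$$
The map $\Psi$ is real analytic with values in $\Pi_+H^{\sigma,1}\times\mathbb R$. Indeed, by Cauchy's formula, $(F+E)\circ g$ is an integral of the functions $K(z-g)$ over a fixed contour, and these are analytic in $g$ by a Neumann series in $H^{\sigma,1}$. The functions $(g'/f')^{\pm1}$ are bounded and holomorphic in $|\zeta|>1$. So, by Lemma \ref{lem:C}(i), $\Psi=0$ means that $F_g=F+E$ and that $\Gamma_g$ encloses the same signed area as $\Gamma(t)$.

We linearize at $(g,E)=(f(t),0)$ in a direction $\dot g$. On the circle $S'\circ f=-\overline{\zeta f'}/(\zeta f')$. Moreover $\zeta f'\,\dot g\,(S^e)'\circ f$ is bounded and holomorphic in $|\zeta|>1$, so it is annihilated by $\Pi_+$. Using \eqref{Sprime} we find
$$
\pa_g\Psi[\dot g]=\Big(2\Pi_+v,\ \int_\bT v\,d\theta\Big),\qquad v:=\re\big(\dot g\,\overline{\zeta f'}\big).
$$
This is an isomorphism, because these data determine the real function $v$, and $\dot g=\zeta f'\cP[v/|f'|^2]$. The implicit function theorem gives a solution $g=\mathcal G(t,E)$, analytic in $t\in[0,T_2]$ and in small $E$, with $\mathcal G(t,0)=f(t)$.

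\smallskip
{\it Step 2: the capillary term.} Let $E$ be small in $H^\infty(B(t_j))$, let $g=\mathcal G(t,E)$, and fix $t'\in(t_{j+1},t_j)$. The function $S_g^e\circ g=\bar g+\iota g-(F+E)\circ g$ has no positive modes and is close in $H^{\sigma,1}$ to its value for $E=0$. By \eqref{Sprime}, $S_g'\circ g$ is therefore uniformly close to $S'\circ f$ on the preimage of the region between $\Gamma_g$ and $\Gamma(t')$. Since $t_j<T_d$, the function $S_g'$ does not vanish in this region. We can thus move the contour and set
$$
\cT(t,E):=2i(\cC_g\tau)''=\frac1\pi\oint_{\Gamma(t')}S_g'(z)^{-1/2}K''(z-\cdot)\,dz .
$$
This is a real analytic map from a ball of $H^\infty(B(t_j))$ into $H^\infty(B(t_{j+1}))$, uniformly in $t$.

\smallskip
{\it Step 3: Picard iterates.} Let $E_0:=0$ and $E_{j+1}(t):=\e\int_0^t\cT(t',E_j(t'))\,dt'$. By induction, $E_{j+1}-E_j=O(\e^{j+1})$ in $H^\infty(B(t_{j+1}))$, and $E_1=\e F_1$. Take $g:=\mathcal G(t,E_N(t))$. Then $g(0)=f(0)$, $\|g-f\|_{\sigma,1}\le C\e$, and $F_g=F+\e F_1+O(\e^2)$. By \eqref{Ft},
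$$
\cC_g\Big[\frac{2\cR_\e[g]}{\zeta g'}\Big]=\e\cT(t,E_{N-1})-\e\cT(t,E_N)=O(\e^{N})\qquad\text{in }H^\infty(B(t_{N+1})).
$$
Lemma \ref{lem:C}(i) gives $\|\Pi_+\cR_\e[g]\|_{L^2}\le C\e^N$. The function $\cR_\e[g]$ is real, and it has zero average because the signed area grows at the rate $2\pi$. This proves \eqref{app}. \qed

\paragraph{Proof of Proposition \ref{prop:st}: the Carleman estimate.} Solving for the time derivative in \eqref{PG}, any family of maps \eqref{maps} satisfies
$$
g_t=\cN_0(g)+\e\cN_1(g)+\zeta g'\cP\big[\cR_\e[g]/|g'|^2\big],
$$
where $\cN_0(g):=\zeta g'\cP[|g'|^{-2}]$ and $\cN_1(g):=-\zeta g'\cP[|g'|^{-2}|D|\kappa]$. Near $f(t)$, the maps $\cN_0:H^2\to L^2$ and $\cN_1:H^4\to L^2$ are smooth.

Let $\mu:=f_t/(\zeta f')=\cP[|f'|^{-2}]$ and $\delta:=f^\e-g$. We have
$$
d\cN_0(f)\delta=\mu D\delta-\zeta f'\,\cP\big[|f'|^{-2}(\phi+\bar\phi)\big],\qquad \phi:=\delta'/f' .
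$$
The function $\phi$ has no positive modes, and the commutator of $\cP$ with a smooth function is smoothing. Hence $\cP[|f'|^{-2}(\phi+\bar\phi)]=2(\re\mu)\phi+O(\|\delta\|)$, where $\|\cdot\|$ is the norm of $L^2(\bT)$. It follows that $d\cN_0(f)\delta=-\bar\mu D\delta+O(\|\delta\|)$. With $L:=\pa_t+\bar\mu D$, the bounds \eqref{app} give
$$
\|L\delta\|\le C\big(\|\delta\|+\|\delta\|_{H^2}^2+\e\|\delta\|_{H^4}+\e^N\big).
$$
All the Sobolev norms of $\delta$ are bounded. Thus $\|\delta\|_{H^2}^2\le\|\delta\|\,\|\delta\|_{H^4}\le C\|\delta\|$. Also $\e\langle k\rangle^4\le1+\e^N\langle k\rangle^{4N}$, so that $\e\|\delta\|_{H^4}\le\|\delta\|+C\e^N$. We conclude that
\begin{equation}\label{ineq}
\|L\delta\|\le C\|\delta\|+C\e^N,\qquad \delta(0)=0 .
\end{equation}

The map $(\theta,t)\mapsto z=f$ is a diffeomorphism onto the region swept by the interface. Since $L\bar f=0$ and $Lf=2(\re\mu)\zeta f'\neq0$, in the variable $z$ the operator $L$ is a nonvanishing multiple of $\pa_z$. For a smooth real $\varphi$ and $u\in H^1_0$, an integration by parts gives, with $v=e^\varphi u$,
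$$
\int e^{2\varphi}|\pa_zu|^2=\int|(\pa_{\bar z}+\varphi_{\bar z})v|^2+\frac12\int(\Delta\varphi)|v|^2 .
$$
We regard $t$ as a function of $z$, with $\nabla t\ne0$, and take $\varphi=\ell\psi$, $\psi:=e^{-\gamma t}$, $\ell>0$. For a large $\gamma$, depending only on $f$, we have $\Delta\psi>0$. Hence, if $u$ vanishes at $t=0$ and at $t=T_2$,
\begin{equation}\label{carl}
\ell\int_0^{T_2}e^{2\ell\psi}\|u\|^2dt\le C\int_0^{T_2}e^{2\ell\psi}\|Lu\|^2dt .
\end{equation}
Let $T':=(T_1+T_2)/2$, and apply \eqref{carl} to $u=\chi(t)\delta$, where $\chi=1$ on $[0,T']$ and $\chi(T_2)=0$. For large $\ell$ the term $C\|\delta\|$ in \eqref{ineq} is absorbed, and we get
$$
\int_0^{T_1}\|\delta\|^2dt\le C\e^{2N}e^{2\ell}+Ce^{-2\ell(\psi(T_1)-\psi(T'))} .
$$
With $\ell=\frac N2\log\frac1\e$ the right hand side is at most $C\e^{\beta'N}$, where $\beta':=\psi(T_1)-\psi(T')\in(0,1)$. Since $\|\delta_t\|$ is bounded and $\delta(0)=0$, we deduce $\sup_{t\le T_1}\|\delta\|^2\le C\e^{\beta'N/2}$. Finally $\|\delta\|_{C^1}\le C\|\delta\|_{H^2}\le C\|\delta\|^{1/2}$, and the proposition holds with $\beta=\beta'/8$. \qed

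\section{Elliptic bubbles: convergence and breakdown}\label{sec:3}

In this section we prove Theorem \ref{thm:2}. We first establish convergence in a complex strip. We then use this information to estimate the moments of high order.
\\[1mm]
{\bf Polar coordinates.} Let $G(\eta)$ be the Dirichlet-Neumann operator of $\{y<\eta(x)\}\subset\bT\times\mathbb R$. It is defined by $G(\eta)\psi=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$, where $\Phi$ is the bounded harmonic function with trace $\psi$. We use the following result, which is \cite[Theorem 1.2]{BMV} with $d=1$ and $s_0=2$.

\begin{teo}\label{thm:BMV}
{\bf (Berti-Maspero-Ventura)} Let $r\ge\frac72$ with $r+\frac12\in\mathbb N$. There are $\delta_r,C_r>0$, independent of $\sigma\ge0$, such that $\eta\mapsto G(\eta)\in\mathcal L(H^{\sigma,r},H^{\sigma,r-1})$ is analytic on the set of complex valued $\eta\in H^{\sigma,r}$ with $\|\eta\|_{\sigma,7/2}<\delta_r$, and
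$$
\|G(\eta)\psi\|_{\sigma,r-1}\le C_r\big(\|\psi\|_{\sigma,r}+\|\eta\|_{\sigma,r}\|\psi\|_{\sigma,7/2}\big).
$$
\end{teo}

The conformal map $z=ae^{-y+ix}$ sends $\{y<-\eta\}$ onto the exterior of a polar graph. There $p-y$ is bounded and harmonic, with trace $\eta-\e\kappa$ up to a constant. The flux $-\pa_np\,ds$ is conformally invariant, and it equals $a^2e^{2\eta}(\dot a/a+\eta_t)\,dx$. In the time variable $s:=\log a$, the problem \eqref{HS} therefore becomes
\begin{equation}\label{polar}
\eta_s=\cA(\eta)-\e e^{-s}\cB(\eta),
\end{equation}
where
$$
\cA(\eta):=e^{-2\eta}\big(1+G(-\eta)\eta\big)-1,\qquad \cB(\eta):=e^{-2\eta}G(-\eta)\Big[e^{-\eta}\frac{1+\eta_x^2-\eta_{xx}}{(1+\eta_x^2)^{3/2}}-1\Big].
$$
Note that $\cA(\eta_*)=0$, $d\cA(0)=|D|-2$ and $d\cB(0)=|D|(D^2-1)$.

Until the end of the next proof we abbreviate $\|\cdot\|_r:=\|\cdot\|_{\sigma,r}$, and $C$ is absolute. We also use the tame product estimate $\|uv\|_r\le C(\|u\|_r\|v\|_1+\|u\|_1\|v\|_r)$, $r\ge1$, see \cite[Lemma B.2]{BMV}. Together with Theorem \ref{thm:BMV} it gives an absolute $\delta>0$ such that, on $\|\eta\|_6\le\delta$, the maps $\cA,\cB$ are analytic and
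\begin{equation}\label{tame}
\|\cA(\eta)\|_{11/2}\le C\|\eta\|_{13/2},\qquad\|\cB(\eta)\|_{9/2}\le C\|\eta\|_{15/2},\qquad\|\cB(\eta)\|_{13/2}\le C\|\eta\|_{19/2}.
\end{equation}
For $\|\eta\|_6\le\delta/4$, apply the Cauchy estimates to $(\lambda,\nu)\mapsto\cA(\lambda\eta+\nu w)$ on the bidisc with radii $\delta/(2\|\eta\|_6)$ and $\delta/(2\|w\|_6)$, and do the same for $\cB$. This yields
\begin{equation}\label{dtame}
\begin{aligned}
\|(d\cA(\eta)-d\cA(0))w\|_{11/2}&\le C\big(\|\eta\|_6\|w\|_{13/2}+\|\eta\|_{13/2}\|w\|_6\big),\\
\|(d\cB(\eta)-d\cB(0))w\|_{9/2}&\le C\big(\|\eta\|_6\|w\|_{15/2}+\|\eta\|_{15/2}\|w\|_6\big).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:conv}
{\bf (Convergence)} There is an absolute $c_0\in(0,\frac12)$ with the following property. Let $b\le b_0:=c_0^2/2$, $s_1:=\log(c_0b^{-1/2})$ and $\sigma(s):=s_1-s+e^{-2s}$. For small $\e$, equation \eqref{polar} has a solution $\eta^\e$ on $[0,s_1]$ with $\eta^\e(0)=\eta_*$ and
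$$
\|\eta^\e-\eta_*\|_{\sigma(s),6}\le C_b\,\e .
$$
Both $\eta^\e$ and $\eta_*$ satisfy $|\eta|,|\eta_x|\le\frac12$ for $|\operatorname{Im}x|\le\sigma(s)$. Any smooth solution of \eqref{HS} with the same initial curve coincides with this one as long as both are defined.
\end{prop}

\begin{proof}
We use the norms with $\sigma=\sigma(s)$. By \eqref{ell}, $\|\eta_*\|_{10}\le Cbe^{2\sigma}\le Cc_0^2e^{-2s}$. Let $w:=\eta-\eta_*$ and $y:=\|\eta_*\|_{10}+\|w\|_6$. By \eqref{tame} and \eqref{dtame}, as long as $y\le\delta/4$,
$$
w_s=(|D|-2)w-\e e^{-s}|D|(D^2-1)w+R_1+\e e^{-s}R_2-\e e^{-s}\cB(\eta_*),
$$
with $\|R_1\|_{11/2}\le Cy\|w\|_{13/2}$, $\|R_2\|_{9/2}\le Cy\|w\|_{15/2}$ and $\|\cB(\eta_*)\|_6\le C$. Now $\sigma'=-1-2e^{-2s}$ and $|k|(k^2-1)\ge\frac12\langle k\rangle^3-1$. Therefore
$$
\frac12\frac d{ds}\|w\|_6^2\le(Cy-2e^{-2s})\|w\|_{13/2}^2+\e e^{-s}\Big(Cy-\frac12\Big)\|w\|_{15/2}^2+C\|w\|_6^2+C\e\|w\|_6 .
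$$
If $c_0$ is small and $\|w\|_6\le c_0^2e^{-2s_1}$, the first two terms are nonpositive, and so $\|w\|_6\le C\e e^{Cs}$. For small $\e$ this closes the bootstrap on $[0,s_1]$. The estimate holds equally for the Fourier-Galerkin truncations of the equation for $w$. Since $\sigma\ge e^{-2s_1}>0$, Montel's and Ascoli's theorems give a solution in the limit.

For uniqueness, let $v$ be the difference of two smooth solutions of \eqref{polar} which are small in $H^6$. By \eqref{dtame} with $\sigma=0$,
$$
\frac12\frac d{ds}\|v\|_6^2\le-\frac14\e e^{-s}\|v\|_{15/2}^2+C'\|v\|_{13/2}^2+C'\e\|v\|_6\|v\|_{15/2}\le C'_\e\|v\|_6^2 ,
$$
where $C'$ depends on the two solutions. A smooth solution of \eqref{HS} which agrees with $\eta^\e$ at some time remains such a polar graph for a short time. So the two coincide.
\end{proof}

Since $\frac12b^{-1/2}\le a_d\le b^{-1/2}$, item 1 of Theorem \ref{thm:2} follows for any $C_*\ge1/c_0$.

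\paragraph{The moments.} We turn to item 2. From now on the constants may depend on $b$. Let $A:=\big(\frac{1+b}{1-b}\big)^{1/2}$ be the major semi-axis of $\Gamma(0)$, so that $z_0=Aa_d>A$. Put $\rho(t):=a(t)/(2A)$. We choose a time $T_1$ in one of two ways:
$$
T_1:=0\quad(\text{any }b),\qquad\text{or}\qquad a(T_1):=c_0b^{-1/2}\quad(b\le b_0).
$$
Set $\rho_1:=\rho(T_1)$ and $\Lambda:=z_0/\rho_1\ge2$. Define $T_2$ and $T$ by
\begin{equation}\label{times}
\rho(T_2)=2z_0,\qquad \rho(T)=256A^4\Lambda^8z_0 .
\end{equation}
Then $T_1<T_2$ and $T_2+1<T$. With the second choice of $T_1$, both $A$ and $\Lambda$ are bounded by absolute constants, so $a(T)\le C_*a_d$ for an absolute $C_*$. It is thus enough to prove item 2 with this $T$.

Suppose that, for arbitrarily small $\e$, there is a smooth solution on $[0,T]$ such that $w:=\eta^\e-\eta_*$ satisfies $\|w\|_{H^2}\le c$. The constant $c$ will be small, and the constants $C$ do not depend on it. Both $\Gamma^\e(t)$ and $\Gamma(t)$ lie in $|z|\ge\rho(t)$ and have bounded length. Let $B^\e(t)$ be the bubble bounded by $\Gamma^\e(t)$, and define
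$$
M[h](t):=\int h\,\big(1_{B^\e(t)}-1_{B(t)}\big)\,dA,\qquad m_k:=M[z^{-k}] .
$$
The areas agree, so $M[1]=0$. If $h$ is holomorphic near the closures of both fluid domains and vanishes at infinity, then \eqref{mom} gives
\begin{equation}\label{Mdot}
\frac d{dt}M[h]=\e\oint_{\Gamma^\e(t)}h''\tau\,dz .
\end{equation}
Let $J_k(t):=\int_0^t\oint_{\Gamma(t')}(z^{-k})''\tau\,dz\,dt'$ be the corresponding quantity for the ellipses.

\begin{lem}\label{lem:J}
For all $k\ge1$ and $t\le T$ we have $|J_k(t)|\le Ck^{1/2}z_0^{-k}$. For large even $k$ we have $|J_k(T_2)|\ge C^{-1}k^{1/2}z_0^{-k}$. Moreover
\begin{equation}\label{mT1}
|m_k(T_1)-\e J_k(T_1)|\le C\e^2k^3\rho_1^{-k} .
\end{equation}
\end{lem}

\begin{proof}
By scaling, $J_k(t)=k(k+1)I_k\int_1^{a(t)}\alpha^{-k}d\alpha$, where $I_k:=\oint_{\Gamma(0)}z^{-k-2}\tau\,dz$. By Appendix \ref{app:B}, $\tau=S'(\cdot,0)^{-1/2}$ is odd and holomorphic in $A<|z|<z_0$. Its only singularities on $|z|=z_0$ are inverse square roots at $\pm z_0$. By Darboux's theorem, $I_k=0$ for odd $k$, and $k^{1/2}z_0^k|I_k|$ has a positive limit along even $k$. This proves the bounds on $J_k$.

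The estimate \eqref{mT1} is trivial if $T_1=0$. Otherwise the solution on $[0,T_1]$ is the one of Proposition \ref{prop:conv}. For a polar graph $z=ae^{\eta+ix}$ we have
\begin{equation}\label{integrand}
\oint(z^{-k})''\tau\,dz=\frac{k(k+1)}{a}\int_\bT z^{-k}e^{-\eta}\frac{(\eta_x+i)^2}{\sqrt{1+\eta_x^2}}\,dx .
\end{equation}
We shift the contour to $\operatorname{Im}x=s-s_1$, where $|z|\ge a(T_1)e^{-1/2}\ge\rho_1$. Since $w$ and $w_x$ are $O(\e)$ there, the integrals \eqref{integrand} for $\eta^\e$ and $\eta_*$ differ by at most $C\e k^3\rho_1^{-k}$. Integrating \eqref{Mdot} gives \eqref{mT1}.
\end{proof}

The next lemma improves the assumed smallness of $w$ to a power of $\e$.

\begin{lem}\label{lem:pow}
{\bf (H\"older bound)} If $c$ is small, then $\|w(t)\|_{H^1}\le C\e^{1/6}$ for $t\le T_2$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:J} and \eqref{Mdot}, $|m_k(T)|\le C\e k^3\rho_1^{-k}$. Directly from the definition,
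\begin{equation}\label{mT}
|m_k(T)|\le C\rho(T)^{-k} .
\end{equation}
Taking the geometric mean of the two bounds and using \eqref{times}, we get
\begin{equation}\label{gm}
|m_k(T)|\le C\e^{1/2}k^{3/2}(16A^2z_0)^{-k} .
\end{equation}
Let $X(t):=\|w(t)\|_{L^2}^{3/4}\le c^{3/4}$. For small $c$, interpolation gives $\|w(t)\|_{L^\infty}\le X(t)$. Given $t_0\le T_2$, choose $t\in[t_0,T]$ maximizing $X-\log a$. Then $X(t_0)\le X(t)$, and $t\le T_2+1$ if $c$ is small. For $t'\ge t$ we have $X(t')\le X(t)+\log(a(t')/a(t))$. Hence \emph{all the later curves $\Gamma^\e(t')$ lie outside $e^{-X(t)}B(t)$}.

Put $u:=\|w(t)\|_{L^2}$, which we may assume positive, and $N:=\lfloor u^{-4/7}\rfloor$. Then $NX(t)\le1$. For $1\le n\le N$ let $h_n:=\phi^{-n}$, where $\phi$ is the inverse of the conformal map $f(\cdot,t)$ of the ellipse. For small $c$, the function $\phi$ extends holomorphically to the complement of $e^{-X(t)}B(t)$, with $|\phi|\ge e^{-CX(t)}$ and $|\phi'|+|\phi''|\le C$. On that set we thus have $|h_n^{(j)}|\le Cn^j$ for $j\le2$.

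Since $B(t)\subset\{|z|\le8A^2z_0\}$, the coefficient of $z^{-k}$ in the Laurent series of $h_n$ is at most $(8A^2z_0)^k$ in modulus. So \eqref{gm} gives $|M[h_n](T)|\le C\e^{1/2}$. Integrating \eqref{Mdot} over $[t,T]$ we obtain
$$
|M[h_n](t)|\le C\e^{1/2}+C\e n^2 .
$$
On $\Gamma(t)$ we have $h_n=e^{-in\theta}$ and $|z|^2dx=a^2d\theta$, where $\theta$ is the conformal angle. Integrating in the radial direction between the two curves, we find
$$
M[h_n](t)=a^2\int_\bT e^{-in\theta}w\,d\theta+O\big((n+1)u^2\big),\qquad 0\le n\le N ,
$$
with $h_0:=1$. The function $w$ is real, and its modes $|n|>N$ contribute at most $CN^{-2}$ to the $L^2$ norm. Therefore
$$
u\le C\big(N^{1/2}\e^{1/2}+N^{5/2}\e+N^{3/2}u^2+N^{-2}\big)\le C\big(\e^{1/2}u^{-2/7}+\e u^{-10/7}+u^{8/7}\big).
$$
Since $u\le c$, the last term is absorbed. We conclude that $u\le C\e^{7/18}+C\e^{7/17}\le C\e^{1/3}$. Hence $\|w(t_0)\|_{L^2}\le C\e^{1/3}$, and the lemma follows by interpolation with the $H^2$ bound.
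\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:2}, item 2.} We integrate \eqref{Mdot} with $h=z^{-k}$ over three intervals. On $[0,T_1]$ we use \eqref{mT1}. On $[T_1,T_2]$ we use \eqref{integrand} and Lemma \ref{lem:pow}. On $[T_2,T]$ we only use $|z|\ge2z_0$. The result is
$$
|m_k(T)-\e J_k(T_2)|\le C\e^{7/6}k^3\rho_1^{-k}+C\e k^2(2z_0)^{-k} .
$$
We multiply by $z_0^k/\e$ and use Lemma \ref{lem:J}, \eqref{mT} and \eqref{times}. For large even $k$,
$$
k^{1/2}\le C\big(\e^{-1}\Lambda^{-8k}+\e^{1/6}k^3\Lambda^k+k^22^{-k}\big).
$$
Choose $k$ even with $\e^{-1/7}\le\Lambda^k<\Lambda^2\e^{-1/7}$. As $\e\to0$, the left hand side tends to infinity and the right hand side tends to zero. This contradiction completes the proof. \qed

\appendix

\section{Basic properties of the Cauchy transform}\label{app:A}

\noindent{\bf Proof of Lemma \ref{lem:C}.} (i) By Cauchy's formula $\cC_gE=E$ in $B_g$, so we may assume $E=0$. By the Plemelj formula and Cauchy's theorem, $\cC_g\phi=0$ in $B_g$ if and only if $\phi$ extends holomorphically to the fluid, the extension being $O(1/z)$ in the radial case and bounded in the channel. In both cases this means that $\zeta g'\,\phi\circ g$ extends to a bounded holomorphic function in $|\zeta|>1$.

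(ii) We have $V\,ds=(1-\e|D|\kappa+\cR_\e[g])\,d\theta$. The function $h\circ g$ has only strictly negative modes. So its average vanishes and $|D|(h\circ g)=i\pa_\theta(h\circ g)$. Since $i\kappa\,dz=d\tau$,
$$
-\int_\bT(h\circ g)|D|\kappa\,d\theta=-i\oint\kappa h'\,dz=-\oint h'\,d\tau=\oint h''\tau\,dz ,
$$
which proves \eqref{mom}. By Stokes' theorem and $\pa_{\bar z}(\bar z+\iota z)=1$, we have $\pa_tF_g(\xi)=\frac1\pi\oint K(z-\xi)V\,ds$. Now \eqref{Ft} follows from \eqref{mom} with $h=K(\cdot-\xi)$ and $dz=i\zeta g'\,d\theta$. \qed

\section{The explicit solutions}\label{app:B}

\noindent{\bf Proof of Corollary \ref{cor}.} Differentiating $S(f(\zeta))=\overline{f(1/\bar\zeta)}$ gives
$$
S'(f(\zeta))=-\frac{\overline{f'(1/\bar\zeta)}}{\zeta^2f'(\zeta)} .
$$
So the zeros of $S'$ in the fluid are the points $f(1/\bar\zeta_0)$, where $\zeta_0$ is a zero of $f'$ in the unit disc, and the multiplicities agree.

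For the finger \eqref{finger} put $\nu:=1-2\lambda\in(0,1)$. Then $\zeta f'=(\zeta-\nu q)/(\zeta+q)$, and $S'$ has the single simple zero
\begin{equation}\label{z0f}
z_0(t)=f\Big(\frac1{\nu q}\Big)=-\log\nu+2(1-\lambda)\log\frac{1+\nu q^2}{1-q^2} .
\end{equation}
Since $\dot q>0$, we have $\dot z_0>0$. The air lies in $\re z<f(1,t)$, and $f(1,t)$ increases to $+\infty$.

For the bubble \eqref{nfold} we have $f'=a(1-q\zeta^{-n})$. The zeros of $S'$ are simple. They are the rotations by multiples of $2\pi/n$ of
\begin{equation}\label{z0b}
z_0(t)=f(q^{-1/n})=aq^{-1/n}\Big(1+\frac{q^2}{n-1}\Big).
\end{equation}
Here $aq^{-1/n}$ is a constant times $a^{2/n}$, and $\dot a>0$, $\dot q\ge0$. So again $\dot z_0>0$. The air lies in $|z|<f(1,t)$. If $n=2$, then $f(1,t)\to\infty$. If $n\ge3$, the lifespan ends when $q=1$, and at that time $f(1,t)=z_0(t)>z_0(0)$.

In all cases $f(1,0)<z_0(0)$, so the tip reaches $z_0(0)$ at a time strictly within the lifespan. Before that time no zero, present or past, belongs to the closure of the air region. This time is therefore $T_d$. Finally $\pa_tS'=-S''\dot z_0\ne0$ at $(z_0(0),0)$, and $S'(z_0(0),t)\neq0$ for $0<t\le T_d$ because the zeros have moved away. This proves \eqref{H}. \qed

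\end{document}
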